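\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{alg}[thm]{Algorithm}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\poly}{poly}

\begin{document}
\title[Medians and means in buildings]{Computing medians and means in Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 90C25; 51E24; Secondary: 68Q25; 16G20; 26D15}
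\keywords{Hadamard space, mean, median, Euclidean building, quiver representation, noncommutative rank, Brascamp--Lieb inequality, polynomial identity testing.}

\begin{abstract}
We prove that the weighted Fr\'echet mean of points in the Euclidean building of $\GL_n$ can be computed exactly in deterministic polynomial time. A geometric median can be approximated within $\eps$ in time polynomial in the input length and $\log(1/\eps)$. This covers the Bruhat--Tits buildings over $\Q_p$ and $\F_q((T))$ and the space of weighted flags over a finite field. The main tool is an algorithm which maximizes a linear function of the dimension vector over the subrepresentations of a quiver representation, with a number of field operations that does not depend on the weights. Earlier algorithms were polynomial only for weights written in unary.

The same tool determines the complexity of deciding whether a Brascamp--Lieb constant is finite, for rational exponents written in binary. This problem is solvable in randomized polynomial time, and it is polynomial-time equivalent to polynomial identity testing.
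\end{abstract}

\maketitle

\section{Introduction}

Let $a_1,\dots,a_N$ be points of a Hadamard space, and let $w_1,\dots,w_N$ be positive weights with sum one. Consider the convex functions
\begin{equation}\label{eq:objectives}
 f_1(x):=\sum_{i=1}^N w_i\,d(x,a_i),\qquad f_2(x):=\sum_{i=1}^N w_i\,d(x,a_i)^2 .
\end{equation}
A minimizer of $f_1$ is a \emph{geometric median}, and the unique minimizer of $f_2$ is the \emph{Fr\'echet mean}. Ba\v{c}\'ak \cite{bacak} showed how to approximate both by a splitting proximal point algorithm, and the mean also by Sturm's law of large numbers \cite{sturm}. These methods need little more than the ability to compute geodesics. Their guarantees, like those of the later subgradient methods \cite{glln-sub}, are polynomial in the reciprocal of the error, and so exponential in the number of digits required. In a cubical complex one can use cutting planes cell by cell \cite{glln-cub}, but there may be exponentially many cells to examine.

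We give polynomial-time algorithms for a basic class of singular Hadamard spaces, the Euclidean buildings of $\GL_n$. They are the non-archimedean counterparts of the manifold $P(n,\R)$ of positive definite matrices. Finding their means contains an algebraic optimization problem which, to our knowledge, was not known to be solvable in polynomial time.

\subsection*{Euclidean buildings}
Let $K$ be a field with a valuation $v$, of one of the following kinds:
\begin{enumerate}
 \item[(a)] $K=\F_q$ with the trivial valuation;
 \item[(b)] $K=\Q$ with the $p$-adic valuation;
 \item[(c)] $K=\F_q(T)$ with the $T$-adic valuation.
\end{enumerate}
The building $\cB(K^n)$ is the space of splittable norms on $K^n$. Its definition and the encoding of its points are given in Section~\ref{sec:preli}. In case (a) a point is a flag of subspaces with real weights attached. In cases (b) and (c) we obtain the extended Bruhat--Tits buildings of $\GL_n(\Q_p)$ and $\GL_n(\F_q((T)))$. The dimension $n$ and the field are part of the input, and all numbers are written in binary.

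\begin{thm}[Means and medians]\label{thm:main}
Let $a_1,\dots,a_N\in\cB(K^n)$ and rational weights $w_1,\dots,w_N$ be given.
\begin{enumerate}
 \item The Fr\'echet mean can be computed exactly in deterministic polynomial time.
 \item For rational $\eps\in(0,1)$, a point $x$ with $f_1(x)\le\min f_1+\eps$ can be computed in deterministic time polynomial in the input length and $\log(1/\eps)$.
\end{enumerate}
\end{thm}

\subsection*{Optimal subrepresentations}
A \emph{quiver representation} over a field $F$ consists of finite-dimensional spaces $V_1,\dots,V_m$ and a list of linear maps, each from some $V_j$ to some $V_l$. A \emph{subrepresentation} is a tuple $W$ of subspaces $W_j\subset V_j$ respected by all the maps. Given weights $\theta_j\in\Q$, we want to maximize
\[
 \theta(W):=\sum_{j=1}^m\theta_j\dim W_j .
\]
When $\theta(V)=0$, the maximum is zero exactly if the representation is semistable in the sense of King \cite{king}. Theorem~\ref{thm:main} rests on the following result.

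\begin{thm}[Optimal subrepresentations]\label{thm:quiver}
Let $F$ be a finite field or $\Q$. There is a deterministic algorithm which finds a subrepresentation maximizing $\theta$. The number of arithmetic operations and zero tests in $F$ is polynomial in $\sum_j\dim V_j$ and the number of maps, and is independent of the weights. All other computation takes polynomial time. In particular, over finite fields the algorithm runs in polynomial time.
\end{thm}

The case of small integer weights reduces to computing the noncommutative rank of a space of matrices, by repeating each $V_j$ exactly $|\theta_j|$ times \cite{dm,huszar}. That rank is computable in polynomial time by results of Garg, Gurvits, Oliveira and Wigderson \cite{ggow-os} and of Ivanyos, Qiao and Subrahmanyam \cite{iqs}. Hamada and Hirai \cite{hh} gave another proof, based on the splitting algorithm of \cite{bacak}. The resulting algorithms for semistability and Harder--Narasimhan filtrations \cite{cheng,ios} are polynomial in $\max_j|\theta_j|$, and so exponential in the length of the weights. Iwamasa, Oki and Soma \cite{ios} removed this dependence for representations whose maps have rank one.

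Our proof follows a plan which goes back to the strongly polynomial flow algorithms of Tardos \cite{tardos} and Orlin \cite{orlin}; see also \cite{dvz} for submodular functions. One solves a rounded problem and contracts the arcs which carry much flow. Here the flow is a large matrix certifying the noncommutative rank. The new step is to extract from its generalized inverse a space of operators which every optimal subrepresentation must respect. We adjoin these operators, and show that this shortens the composition series.

\subsection*{Brascamp--Lieb inequalities}
Given surjective linear maps $B_j\colon\R^n\to\R^{n_j}$ and exponents $p_j\ge0$, the \emph{Brascamp--Lieb constant} is the least $C\in[0,\infty]$ such that
\[
 \int_{\R^n}\prod_j g_j(B_jx)^{p_j}\,dx\le C\prod_j\Bigl(\int_{\R^{n_j}} g_j\Bigr)^{p_j}
\]
for all nonnegative integrable $g_j$ which are not almost everywhere zero. Computing it is a convex problem on the Hadamard manifold $P(n,\R)$; see \cite{svy}. By a theorem of Bennett, Carbery, Christ and Tao \cite{bcct}, it is finite if and only if
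\begin{equation}\label{eq:bcct}
 n=\sum_j p_jn_j\qquad\text{and}\qquad \dim W\le\sum_jp_j\dim B_jW\quad\text{for all subspaces }W\subset\R^n .
\end{equation}
The exponents satisfying \eqref{eq:bcct} form the \emph{Brascamp--Lieb polytope}. Garg, Gurvits, Oliveira and Wigderson \cite{ggow-bl} decide \eqref{eq:bcct} in time polynomial in the input length and the common denominator of the $p_j$, which leaves open the case of exponents written in binary. For maps of rank one the polytope is a matroid polytope \cite{barthe}, and maps of rank two are treated in \cite{fsg,hios}. We obtain the answer for all ranks.

\begin{thm}[Brascamp--Lieb feasibility]\label{thm:bl}
Let the maps $B_j$ and the exponents $p_j$ be rational and written in binary.
\begin{enumerate}
 \item Deciding whether the Brascamp--Lieb constant is finite belongs to $\mathrm{RP}$, and hence to $\mathrm{NP}$. Separation and linear optimization over the Brascamp--Lieb polytope can be done in randomized polynomial time.
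 \item The decision problem is equivalent, under deterministic polynomial-time Turing reductions, to identity testing for arithmetic circuits over $\Z$.
\end{enumerate}
\end{thm}

So the randomness in (1) can be removed from the decision problem if and only if polynomial identity testing is in $\mathrm{P}$. The latter would imply new circuit lower bounds \cite{ki}.

\subsection*{The organization of the paper}
Section~\ref{sec:preli} collects the facts we need about buildings, modules and noncommutative rank. Section~\ref{sec:contraction} proves Theorem~\ref{thm:quiver}. Sections~\ref{sec:mm} and~\ref{sec:bl} deduce Theorems~\ref{thm:main} and~\ref{thm:bl}, and can be read independently of each other.

\section{Preliminaries}\label{sec:preli}

\subsection*{Hadamard spaces.}
We write $(1-s)x+sy$ for the point with parameter $s$ on the geodesic from $x$ to $y$. The functions $d(\cdot,a)$ are convex, and closed balls are convex. The metric projection onto a closed convex set is nonexpansive, so any such set containing $a_1,\dots,a_N$ contains their mean and a median. The mean $\Xi$ satisfies the variance inequality
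\begin{equation}\label{eq:variance}
 f_2(x)\ge f_2(\Xi)+d(x,\Xi)^2
\end{equation}
for every $x$. See \cite{bacak,bh,sturm} for these facts.

\subsection*{Buildings.}
A \emph{norm} on $K^n$, in additive notation, is a function $x\colon K^n\to\R\cup\{\infty\}$ of the form
\[
 x\Bigl(\sum_j c_jb_j\Bigr)=\min_j\bigl(v(c_j)+x_j\bigr)
\]
for some basis $b_1,\dots,b_n$ and real numbers $x_1,\dots,x_n$. We say that the basis \emph{splits} $x$ with \emph{values} $x_j=x(b_j)$. Any two norms $x,y$ have a common splitting basis, and
\[
 d(x,y):=\Bigl(\sum_j\bigl(x(b_j)-y(b_j)\bigr)^2\Bigr)^{1/2}
\]
does not depend on its choice. With this metric the set $\cB(K^n)$ of norms is a Hadamard space. The geodesic from $x$ to $y$ is obtained by interpolating the values in a common splitting basis. See \cite{gi,parreau}, and \cite{cornut} for the trivial valuation.

A point is encoded by a splitting basis and rational values. Polynomials in $T$ are written as lists of coefficients. In cases (b) and (c), let $\pi$ denote $p$ or $T$, respectively. Multiplying $b_j$ by $\pi$ increases $x_j$ by one, and we require that input points be written with values in $[0,1)$. In these two cases the distances between input points are therefore polynomially bounded in the input length. Indeed, $|x(u)-y(u)|$ is at most one more than the largest absolute value of the valuation of a nonzero entry of the transition matrix or its inverse.

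A common splitting basis is found by Gaussian elimination. Let $(b_j)$ split $x$ and $(b'_l)$ split $y$, and write $b'_l=\sum_jc_{jl}b_j$. Choose the pivot $(j,l)$ minimizing $v(c_{jl})+x_j-y_l$. Replacing $b_j$ by $b'_l$ gives another basis splitting $x$. Replacing $b'_{l'}$ by $b'_{l'}-(c_{jl'}/c_{jl})b'_l$ for all $l'\ne l$ gives another basis splitting $y$. The remaining $n-1$ vectors of the two bases span the same hyperplane, and we continue there. Thus squared distances, and points on geodesics with rational parameter, are computable in polynomial time.

\subsection*{Weighted modules.}
It is convenient to replace the maps of a representation by the algebra they generate.

\begin{defi}
A \emph{weighted module} consists of an $F$-vector space $V$ of dimension $n$, a unital subalgebra $\cA\subset\End(V)$, nonzero orthogonal idempotents $e_1,\dots,e_m\in\cA$ with sum $1$, and weights $\theta_1,\dots,\theta_m\in\Q$. For a subquotient $S$ of the $\cA$-module $V$ we put
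\[
 \theta(S):=\sum_j\theta_j\dim e_jS .
\]
A submodule is \emph{$\theta$-optimal} if it maximizes $\theta$ among all submodules.
\end{defi}

We store $\cA$ by a basis, which has at most $n^2$ elements. Note that $\theta(W'/W)=\theta(W')-\theta(W)$. A quiver representation gives a weighted module: take $V=\bigoplus_jV_j$, and let $\cA$ be generated by the projections $e_j$ and the given maps. The submodules are then the subrepresentations. A basis of $\cA$ is found by multiplying by generators until the span stabilizes.

\begin{lem}\label{lem:monotone}
If $\theta_j<\theta'_j$ for all $j$, then every $\theta$-optimal submodule $W$ is contained in every $\theta'$-optimal submodule $W'$.
\end{lem}
\begin{proof}
Let $S=W/(W\cap W')\cong(W+W')/W'$. Optimality gives $\theta(S)\ge0\ge\theta'(S)$, which forces $S=0$.
\end{proof}

\subsection*{Noncommutative rank.}
For a linear space $\cM$ of maps $P\to Q$ and a subspace $U\subset P$, let $\cM U$ be the span of all the images of $U$. We use the following theorem from \cite{iqs}.

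\begin{thm}[Ivanyos, Qiao, Subrahmanyam]\label{thm:iqs}
Let $F$ be a finite field or $\Q$, let $\cM$ be given by a basis, and put $c:=\max_U(\dim U-\dim\cM U)$. A deterministic algorithm, using a number of operations polynomial in $\dim P+\dim Q$, finds a subspace $U$ attaining $c$, a polynomially bounded integer $h\ge1$, and a map
\[
 \phi\in\cM\otimes\End(F^h),\qquad \phi\colon P\otimes F^h\to Q\otimes F^h,
\]
with $\dim\ker\phi=hc$.
\end{thm}

Here and below, operations in $F$ are arithmetic operations and zero tests. The theorem is stated in \cite{iqs} for square matrices, and the rectangular case follows by padding with zeros. Small finite fields are treated there by passing to an extension of logarithmic degree, which increases $h$ by a logarithmic factor.

Consider a weighted module with integer weights $\sigma_j$, and an integer $h\ge1$. Let $I$ be an index set containing $h\sigma_j$ indices of type $j$ for each $\sigma_j>0$. Let $J$ contain $h|\sigma_j|$ indices of type $j$ for each $\sigma_j<0$. Write $e_\alpha:=e_j$ if the index $\alpha$ has type $j$. For a submodule $W$ put
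\[
 P(W):=\bigoplus_{\alpha\in I}e_\alpha W\subset W^I,\qquad Q(W):=\bigoplus_{\beta\in J}e_\beta W\subset W^J,
\]
and let $P:=P(V)$ and $Q:=Q(V)$. Then
\begin{equation}\label{eq:index}
 h\,\sigma(W)=\dim P(W)-\dim Q(W).
\end{equation}
Call a map $\phi\colon P\to Q$ \emph{admissible} if its $(\beta,\alpha)$ entry belongs to $e_\beta\cA e_\alpha$ for all $\alpha,\beta$. Such a map sends $P(W)$ into $Q(W)$. By \eqref{eq:index},
\begin{equation}\label{eq:weak}
 h\,\sigma(W)\le\dim\ker\phi\qquad\text{for every submodule }W.
\end{equation}

The next lemma is the known reduction for small weights \cite{dm,huszar,ios}, in the form we need.

\begin{lem}[Small weights]\label{lem:small}
With a number of operations polynomial in $n$ and $\max_j|\sigma_j|$, one can find a $\sigma$-optimal submodule $W$, a polynomially bounded integer $h\ge1$, and an admissible map $\phi$ for this $h$ with $\dim\ker\phi=h\,\sigma(W)$.
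\end{lem}
\begin{proof}
Apply Theorem~\ref{thm:iqs} to the space $\cM$ of admissible maps for $h=1$. Let $W$ be the submodule generated by all the components of the vectors in $U$. Then $U\subset P(W)$. Using admissible maps with a single nonzero entry, we see that $\cM U=Q(W)$. Hence $\sigma(W)\ge c$. The elements of $\cM\otimes\End(F^h)$ are the admissible maps for $h$. So \eqref{eq:weak} shows that no submodule has weight greater than $c$.
\end{proof}

\section{The contraction algorithm}\label{sec:contraction}

The algorithm alternates between two operations. Balancing redistributes the weights so that a large weight is witnessed by a simple subquotient. Contraction enlarges the algebra so that no subquotient has large weight.

\subsection*{Balancing.}
We call a weighted module \emph{balanced} if $\theta(S)=\theta_j\dim S$ whenever $S$ is a simple subquotient with $e_jS\ne0$.

\begin{lem}[Balancing]\label{lem:balance}
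With a number of operations polynomial in $n$, one can change the idempotents and the weights so that the module becomes balanced, without changing $V$, $\cA$ or the value of $\theta$ on any submodule.
\end{lem}
\begin{proof}
Fix a basis of each space $e_j\cA e_l$. For $j\ne l$, consider all products $g=ab$ of basis elements $a\in e_j\cA e_l$ and $b\in e_l\cA e_j$. The projection $e$ onto $\im g^n$ along $\ker g^n$ is a polynomial in $g$ without constant term, so $e\in e_j\cA e_j$. If $e\notin\{0,e_j\}$, replace $e_j$ by the two idempotents $e$ and $e_j-e$, give both the weight $\theta_j$, and start again. This preserves $\theta$ and happens fewer than $n$ times. At the end, each of the products $ab$ is either nilpotent or invertible on $e_jV$.

Join $j$ and $l$ by an edge if one of these products $ab$ is invertible on $e_jV$. In that case $ba$ is not nilpotent, so it is invertible on $e_lV$. Thus $a$ is injective on $e_lV$ and $b$ is injective on $e_jV$. It follows that $\dim e_jW=\dim e_lW$ for every submodule $W$. We can therefore replace the weights in each connected component of this graph by their average, again preserving $\theta$.

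It remains to show that a simple subquotient $S$ meets only one component. Let $j$ and $l$ lie in different components. The algebra $\mathcal N:=e_j\cA e_l\cA e_j$, meaning the span of these products, is spanned by nilpotent elements. Such an algebra is nilpotent, by a theorem of Wedderburn. (Otherwise, over the algebraic closure, it would have a full matrix algebra as a quotient, and that quotient would be spanned by matrices of trace zero.) Suppose that $e_jS$ and $e_lS$ are both nonzero. Simplicity gives $\cA e_jS=\cA e_lS=S$, and hence $\mathcal Ne_jS=e_jS\ne0$. This contradicts the nilpotence of $\mathcal N$.
\end{proof}

\subsection*{Contraction.}
The following lemma is the main step of the paper. Its conclusion involves a bound depending on $n$ alone, however large the weights are.

\begin{lem}[Contraction]\label{lem:contract}
Consider a weighted module of dimension $n\ge1$, and integers $\sigma_j$ with $|\theta_j-\sigma_j|\le\frac12$. Assume that
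\begin{equation}\label{eq:tight}
 \sigma(W)\le n\qquad\text{and}\qquad\sigma(W)-\sigma(V)\le n
\end{equation}
for every submodule $W$. With a number of operations polynomial in $n$ and $\max_j|\sigma_j|$, one can find an algebra $\cA'$ with $\cA\subset\cA'\subset\End(V)$ such that
\begin{enumerate}
 \item every $\theta$-optimal $\cA$-submodule is $\cA'$-invariant;
 \item $|\theta(W'/W)|<6n^4$ for all $\cA'$-invariant subspaces $W\subset W'$.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Step 1: a generalized inverse.} Let $h$ and $\phi\colon P\to Q$ be given by Lemma~\ref{lem:small}. By \eqref{eq:index} and \eqref{eq:tight}, the kernel and the cokernel of $\phi$ both have dimension at most $hn$. Choose a complement $P'$ of $\ker\phi$ in $P$ and a complement $Q'$ of $\im\phi$ in $Q$. Define $\psi\colon Q\to P$ to be the inverse of $\phi|_{P'}$ on $\im\phi$, and zero on $Q'$. Thus
\begin{equation}\label{eq:kerpsi}
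 \dim\ker\psi\le hn .
\end{equation}
Composing with the projection $\bigoplus_\beta e_\beta\colon V^J\to Q$, we also regard $\psi$ as an $I\times J$ matrix with entries $\psi_{\alpha\beta}\in\End(V)$. These entries need not lie in $\cA$. For a linear functional $z\in\End(V)^*$, define the scalar matrix
\[
 z(\psi):=\bigl(z(\psi_{\alpha\beta})\bigr)_{\alpha,\beta}\colon F^J\to F^I .
\]

\emph{Step 2: optimal submodules give matrices of low rank.} Let $W$ be $\theta$-optimal. Then $\theta(W)\ge\theta(0)=0$, so $\sigma(W)\ge-n$, and \eqref{eq:index} gives $\dim P(W)\ge\dim Q(W)-hn$. The space $P(W)\cap P'$ has codimension at most $hn$ in $P(W)$. The map $\phi$ sends it injectively into $Q(W)$, and $\psi$ sends the image back into $P(W)$. Consequently, the map
\[
 Q(W)\to P/P(W)
\]
induced by $\psi$ has rank at most $2hn$.

Take a vector $u\in W$ and a functional $\xi\in V^*$ vanishing on $W$, and put $z_{\xi,u}(A):=\xi(Au)$ for $A\in\End(V)$. The matrix $z_{\xi,u}(\psi)$ is the composition
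\[
 F^J\longrightarrow Q(W)\longrightarrow P/P(W)\longrightarrow F^I ,
\]
where the first map is $(y_\beta)\mapsto(y_\beta e_\beta u)$ and the last applies $\xi$ to each component. Therefore
\begin{equation}\label{eq:lowrank}
 \rank z_{\xi,u}(\psi)\le2hn .
\end{equation}

\emph{Step 3: enclosing all matrices of low rank.} We do not search for the functionals $z$ with $\rank z(\psi)\le2hn$. Instead we find a subspace which contains all of them. For a subspace $Z\subset\End(V)^*$ put
\[
 Y(Z):=\sum_{z\in Z}\im z(\psi)\subset F^I .
\]
Choose $Z$ to maximize
\begin{equation}\label{eq:aux}
 (2hn+1)\dim Z-\dim Y(Z).
\end{equation}
This is an instance of Lemma~\ref{lem:small} of polynomial size. Its two spaces are $\End(V)^*$ and $F^I$, with weights $2hn+1$ and $-1$, and its maps send $z$ to the columns of $z(\psi)$.

If $\rank z(\psi)\le2hn$, then $z\in Z$, since otherwise adjoining $z$ would increase \eqref{eq:aux}. Also, \eqref{eq:aux} is nonnegative at its maximum, so $Y:=Y(Z)$ satisfies
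\begin{equation}\label{eq:dimY}
 \dim Y\le(2hn+1)n^2\le3hn^3 .
\end{equation}
Let $\cA'$ be the algebra generated by $\cA$ and
\[
 Z^\perp:=\{A\in\End(V): z(A)=0\text{ for all }z\in Z\}.
\]
If $W$ is $\theta$-optimal, then \eqref{eq:lowrank} shows that all the functionals $z_{\xi,u}$ lie in $Z$. So $\xi(Au)=0$ whenever $A\in Z^\perp$, $u\in W$ and $\xi|_W=0$. This proves (1).

\emph{Step 4: the weights of the remaining submodules.} Let $W$ be any $\cA'$-invariant subspace. Suppose that $y=(y_\alpha)$ is a functional on $F^I$ vanishing on $Y$. For each $\beta\in J$, the operator $\sum_\alpha y_\alpha\psi_{\alpha\beta}$ lies in $Z^\perp$, because $y$ kills every column of $z(\psi)$ for $z\in Z$. Hence this operator preserves $W$. Identifying $V^I$ with $F^I\otimes V$, we conclude that
\[
 \psi(Q(W))\subset F^I\otimes W+Y\otimes V .
\]
Since $\psi$ takes values in $P$ and $P\cap W^I=P(W)$, it follows that
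\[
 \dim\psi(Q(W))\le\dim P(W)+n\dim Y .
\]
Together with \eqref{eq:kerpsi} and \eqref{eq:dimY}, this gives $\dim Q(W)\le\dim P(W)+3hn^4+hn$. By \eqref{eq:index} and \eqref{eq:tight},
\[
 -4n^4\le\sigma(W)\le n .
\]
For $\cA'$-invariant $W\subset W'$ we obtain $|\theta(W'/W)|\le5n^4+n/2<6n^4$, which is (2).
\end{proof}

\subsection*{The algorithm.}
Throughout, $V$ is a subquotient of the original space, and $n$ is its current dimension. Idempotents which act as zero are discarded.

\begin{alg}[Optimal submodule]\label{alg:main}
Repeat the following round.
\begin{enumerate}
 \item Balance the module by Lemma~\ref{lem:balance}. If $V=0$ or all weights vanish, stop and return the preimage of the zero submodule in the original space.
 \item Let $\tilde\theta$ be the positive multiple of $\theta$ with $\max_j|\tilde\theta_j|=6n^4$. Let $\sigma_j$ be an integer nearest to $\tilde\theta_j$.
 \item By Lemma~\ref{lem:small}, find submodules $W^-$ and $W^+$ which are optimal for the weights $(\sigma_j-1)$ and $(\sigma_j+1)$, respectively.
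 \item If $W^-\ne0$ or $W^+\ne V$, replace $V$ by $W^+/W^-$. Otherwise replace $\cA$ by the algebra $\cA'$ which Lemma~\ref{lem:contract} gives for $\tilde\theta$ and $\sigma$.
\end{enumerate}
\end{alg}

\begin{proof}[Proof of Theorem~\ref{thm:quiver}]
We show that each completed round preserves the set of optimal submodules and strictly decreases the composition length of $V$.

Since $\sigma_j-1<\tilde\theta_j<\sigma_j+1$, Lemma~\ref{lem:monotone} shows that every $\theta$-optimal submodule lies between $W^-$ and $W^+$. Passing to $W^+/W^-$ changes $\theta$ by an additive constant on these submodules. So the first alternative in step (4) preserves the optimal submodules. It also decreases the composition length, because the subquotient is proper.

In the second alternative, the optimality of $W^-=0$ and $W^+=V$ says that
\[
 \sigma(W)-\dim W\le0\qquad\text{and}\qquad\sigma(W)+\dim W\le\sigma(V)+n
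\]
for all submodules $W$. Thus \eqref{eq:tight} holds and Lemma~\ref{lem:contract} applies. By its part (1), the optimal submodules for $\cA$ and $\cA'$ are the same.

Choose $j$ with $|\tilde\theta_j|=6n^4$. Every composition series for $\cA$ has a factor $S$ with $e_jS\ne0$, and $|\tilde\theta(S)|\ge6n^4$ because the module is balanced. By Lemma~\ref{lem:contract}(2), a composition series for $\cA'$ has no such factor. It is therefore a chain of $\cA$-submodules which can be properly refined. Hence the composition length for $\cA'$ is smaller than that for $\cA$.

The number of completed rounds is thus at most the original dimension. When the algorithm stops, $\theta$ vanishes on all submodules, so the returned submodule is optimal.

Each round starts with at most $n^2$ matrices of size $n\times n$ and uses integer weights of size $O(n^4)$. It therefore needs polynomially many operations in $F$. Finally, the rational weights stay short. After balancing, each has the form
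\[
 \frac{\theta(W')-\theta(W)}{\dim W'-\dim W},
\]
where $W\subset W'$ are subrepresentations of the input and $\theta$ is the original weight.
\end{proof}

\begin{rem}
If all the spaces $V_j$ are one-dimensional, the problem is to find a closed vertex set of maximum weight in a directed graph. The ranks of the blocks of $\psi$ then play the role of flow values, and passing to $\cA'$ adds reverse arcs where these are large. In general there is no distinguished set of arcs. The auxiliary problem \eqref{eq:aux} selects the operators which take their place.
\end{rem}

\section{Computing medians and means}\label{sec:mm}

We first treat the trivial valuation. The other two cases reduce to it, because a small ball in the building is isometric to a ball in a space of flags. Medians are then obtained from weighted means.

\subsection*{Means of flags}
Let $K=\F_q$ and $V=K^n$. A norm $x$ is determined by the decreasing family of subspaces
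\[
 V_t(x):=\{u\in V:x(u)\ge t\},\qquad t\in\R .
\]
The mean turns out to be a Harder--Narasimhan filtration. This description is well known in geometric invariant theory \cite{kempf,cornut-hn}, and we include the short argument.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1) in case \textup{(a)}]
Adding a constant to all norms is an isometry, so we may assume that the $a_i$ are nonnegative. Replacing $x$ by $\max\{x,0\}$ then increases none of the distances $d(x,a_i)$. Hence we need only consider nonnegative $x$. For such $x$ and $y$, a common splitting basis gives
\[
 \sum_jx_j^2=\int_0^\infty2t\dim V_t(x)\,dt,\qquad
 \sum_jx_jy_j=\int_0^\infty\!\!\int_0^\infty\dim\bigl(V_t(x)\cap V_s(y)\bigr)\,ds\,dt .
\]
For a subspace $W\subset V$ define
\[
 \deg W:=\sum_iw_i\int_0^\infty\dim\bigl(W\cap V_s(a_i)\bigr)\,ds .
\]
Then
\begin{equation}\label{eq:layer}
 f_2(x)=\mathrm{const}-2\int_0^\infty\bigl[\deg V_t(x)-t\dim V_t(x)\bigr]\,dt .
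\end{equation}
Call $W$ \emph{$t$-optimal} if it maximizes $\deg W-t\dim W$. By \eqref{eq:layer}, it suffices to find $x$ such that $V_t(x)$ is $t$-optimal for every $t>0$.

We can write $\deg W=\sum_l c_l\dim(W\cap U_l)$ with at most $Nn$ subspaces $U_l$ and positive rationals $c_l$. Consider the representation formed by the inclusions $U_l\to V$, with weights $c_l$ on $U_l$ and $-t$ on $V$. The component in $V$ of an optimal subrepresentation is $t$-optimal. So Theorem~\ref{thm:quiver} finds a $t$-optimal subspace in polynomial time for any rational $t$.

Let $W$ be $t$-optimal and $W'$ be $t'$-optimal, where $t<t'$. Put $r:=\dim W'-\dim(W\cap W')$. Since $\deg$ is supermodular,
\[
 t'r\le\deg W'-\deg(W\cap W')\le\deg(W+W')-\deg W\le tr .
\]
Thus $r=0$, that is, $W'\subset W$.

We now use the parametric method of \cite{es}. We maintain a chain of subspaces, each optimal for some parameter, starting with $0\subset V$. For consecutive members $A\subset B$, which are $t_A$-optimal and $t_B$-optimal, put
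\[
 t:=\frac{\deg B-\deg A}{\dim B-\dim A}\in[t_B,t_A]
\]
and compute a $t$-optimal $W$. The subspaces $A$ and $B$ have equal value at $t$. If this is also the value of $W$, the pair is finished. Otherwise $t_B<t<t_A$, so $A\subsetneq W\subsetneq B$, and we insert $W$.

After at most $2n$ calls we have a flag $0=W_0\subset\dots\subset W_r=V$ and numbers $t_l\ge0$ such that $W_{l-1}$ and $W_l$ are both $t_l$-optimal. The nesting property gives $t_1\ge\dots\ge t_r$. The parameters at which a given subspace is optimal form an interval. So $W_l$ is optimal on $[t_{l+1},t_l]$, while $0$ is optimal for $t\ge t_1$ and $V$ for $t\le t_r$. The norm which equals $t_l$ on $W_l\setminus W_{l-1}$ is therefore the mean.
\end{proof}

We record a consequence of the formula for $t$. If $D_0$ is the product of the denominators of all the weights and input values, then the values of the mean lie in $(n!\,D_0)^{-1}\Z$.

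\subsection*{Means in Bruhat--Tits buildings}
Now consider cases (b) and (c). Let $\cO$ be the valuation ring and $k=\cO/\pi\cO$ the finite residue field. For a norm $x$ and $t\in\R$, put
\[
 \Lambda_t(x):=\{u\in K^n:x(u)\ge t\}.
\]
Any basis splitting $x$ can be rescaled by powers of $\pi$ to have values in $[t,t+1)$. It is then an $\cO$-basis of the lattice $\Lambda_t(x)$.

Fix such a lattice $\Lambda$. For any norm $a$, define a function on $\Lambda/\pi\Lambda\cong k^n$ by
\[
 \rho a(\bar u):=\sup\{a(u):u\in\Lambda\text{ reduces to }\bar u\}.
\]
Some $\cO$-basis of $\Lambda$ splits $a$, as we see by rescaling a common splitting basis of $x$ and $a$. For any such basis, $\rho a$ is split by the reduced basis with the same values. Indeed, the supremum is attained by the lift whose coordinates vanish wherever those of $\bar u$ do. Thus $\rho$ is a map $\cB(K^n)\to\cB(k^n)$, computable in polynomial time.

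\begin{lem}[Local chart]\label{lem:chart}
Let $x\in\cB(K^n)$ and $\delta:=1/(2n)$. Choose $t\in[0,1)$ such that all values of $x$ are at distance at least $\delta$ from $t+\Z$, and let $\Lambda:=\Lambda_t(x)$. Then $\rho$ maps the open ball $B(x,\delta)$ isometrically onto $B(\rho x,\delta)$, and
\begin{equation}\label{eq:chart}
 d(y,a)=d(\rho y,\rho a)\qquad\text{for all }y\in B(x,\delta)\text{ and }a\in\cB(K^n).
\end{equation}
\end{lem}
\begin{proof}
The values of $x$ occupy at most $n$ classes modulo $\Z$, so a suitable $t$ exists.

The equality in \eqref{eq:chart} holds for every $y$ with $\Lambda_t(y)=\Lambda$. To see this, rescale a common splitting basis of $y$ and $a$ so that the values of $y$ lie in $[t,t+1)$. It is then an $\cO$-basis of $\Lambda$, and its reduction splits $\rho y$ and $\rho a$ with the same values.

Let $d(x,y)<\delta$. Rescale a common splitting basis so that the values of $x$ lie in $[t+\delta,t+1-\delta]$. The values of $y$ then lie in $(t,t+1)$, so $\Lambda_t(y)=\Lambda$.

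Conversely, let $d(\rho x,\bar y)<\delta$. The values of $\bar y$ lie in $(t,t+1)$ for the same reason. Lift a splitting basis of $\bar y$ to an $\cO$-basis of $\Lambda$, and let $y$ be the norm which it splits with the same values. Then $\Lambda_t(y)=\Lambda$ and $\rho y=\bar y$. Hence $d(y,x)=d(\bar y,\rho x)<\delta$.
\end{proof}

We call the point $y$ in the last paragraph the \emph{lift} of $\bar y$. The following descent is in the spirit of Hirai's algorithm for the degree of a determinant \cite{hirai}, which also moves through a building by solving problems over the residue field.

\begin{alg}[Computing the mean]\label{alg:mean}
Start with $x:=a_1$ and repeat the following.
\begin{enumerate}
 \item Form the chart $\rho$ at $x$ as in Lemma~\ref{lem:chart}.
 \item Compute the mean $\bar\Xi$ of $\rho a_1,\dots,\rho a_N$ in $\cB(k^n)$ with weights $w_i$. Put $\ell:=d(\rho x,\bar\Xi)$.
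 \item If $\ell<\delta$, return the lift of $\bar\Xi$.
 \item Otherwise choose a power $s$ of $\frac12$ with $\delta/2\le s\ell<\delta$, and replace $x$ by the lift of $(1-s)\rho x+s\bar\Xi$.
\end{enumerate}
\end{alg}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1) in cases \textup{(b)} and \textup{(c)}]
Let $\bar f_2:=\sum_iw_id(\cdot,\rho a_i)^2$. By \eqref{eq:chart}, we have $f_2=\bar f_2\circ\rho$ on $B(x,\delta)$. A point returned in step (3) is therefore a local minimizer of the convex function $f_2$, and so it is the mean.

In step (4), convexity and \eqref{eq:variance} show that $f_2$ decreases by at least
\[
 s\bigl(\bar f_2(\rho x)-\bar f_2(\bar\Xi)\bigr)\ge s\ell^2\ge\delta^2/2 .
\]
Initially $f_2\le D^2$, where $D:=\max_id(a_1,a_i)$ is polynomially bounded. Hence step (4) is executed at most $8n^2D^2$ times.

It remains to bound the length of the encoding of $x$. We keep its values in $[0,2)$. One iteration multiplies its basis matrix by a diagonal matrix with entries in $\{\pi^{-1},1,\pi\}$, and by a lift of a matrix in $\GL_n(k)$. We take the entries of the lift in $\{0,\dots,p-1\}$ or in $\F_q$. The length of the basis thus grows by a fixed polynomial amount per iteration.

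The values of $\rho a_i$ differ from those of $a_i$ by integers, so the values of $\bar\Xi$ always lie in $(n!\,D_0)^{-1}\Z$. Also $\ell^2\le\bar f_2(\rho x)\le D^2$, so $1/s\le4nD$. Starting from $n!\,D_0$, a common denominator for the values of $x$ therefore grows by a factor of at most $4nD$ per iteration. All the comparisons involve only the rational number $\ell^2$, and the whole computation takes polynomial time.
\end{proof}

\subsection*{Medians}
We use the reweighting which underlies Weiszfeld's method, but optimize the weights by the ellipsoid method.

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
For $r\in(0,\infty)^N$ put
\[
 \Phi(x,r):=\sum_iw_i\Bigl(\frac{d(x,a_i)^2}{2r_i}+\frac{r_i}2\Bigr),\qquad G(r):=\min_x\Phi(x,r).
\]
The minimum is attained at the mean $x(r)$ with weights proportional to $w_i/r_i$. For rational $r$, part (1) computes $x(r)$ and $G(r)$ exactly in polynomial time. By the inequality of arithmetic and geometric means,
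\begin{equation}\label{eq:amgm}
 f_1(x(r))\le G(r).
\end{equation}

The function $(u,r)\mapsto u^2/r$ is jointly convex and nondecreasing in $u\ge0$. So $\Phi$ is convex when $x$ moves along a geodesic and $r$ along a segment. It follows that $G$ is convex. The smooth function $\Phi(x(r),\cdot)$ touches $G$ from above at $r$. Hence $G$ is differentiable, with
\[
 \partial_iG(r)=\frac{w_i}2\Bigl(1-\frac{d(x(r),a_i)^2}{r_i^2}\Bigr),
\]
and this gradient is also computable exactly.

Let $D\ge1$ be an integer bounding all $d(a_1,a_i)$, of polynomial length. The closed ball of radius $D$ about $a_1$ contains every $x(r)$ and some median $z$. On the box $[\eps,2D+\eps]^N$, the gradient of $G$ is thus bounded by a polynomial in $D/\eps$. The point with coordinates $r_i=d(z,a_i)+\eps$ belongs to this box and satisfies
\[
 G(r)\le\Phi(z,r)\le f_1(z)+\eps/2 .
\]
The ellipsoid method \cite{gls} minimizes $G$ on the box within $\eps/2$, in time polynomial in the input length and $\log(1/\eps)$. For its output $r$, the point $x(r)$ has the required accuracy by \eqref{eq:amgm}.
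\end{proof}

\section{Brascamp--Lieb inequalities and identity testing}\label{sec:bl}

Consider the representation formed by the maps $B_j\colon\R^n\to\R^{n_j}$, with weight $1$ on $\R^n$ and weight $-p_j$ on $\R^{n_j}$. The inequalities in \eqref{eq:bcct} hold exactly if its optimal value is zero. Over $\Q$, Algorithm~\ref{alg:main} uses few arithmetic operations, but we have no polynomial bound on the length of the numbers it produces. We avoid this difficulty by reducing modulo a prime.

\subsection*{Reduction modulo a prime}
Multiplying the maps and the weights by positive integers does not change the optimal subrepresentations. We may therefore assume that they are integral.

\begin{lem}\label{lem:modp}
Consider a representation with integer matrices and integer weights $\sigma_j$, of total input length $L$. Let $c(F)$ be its optimal value over a field $F$. Then $c(\R)=c(\Q)\le c(\F_\ell)$ for every prime $\ell$. Equality holds for all but at most $2^{\poly(L)}$ primes.
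\end{lem}
\begin{proof}
Clearly $c(\Q)\le c(\R)$. Given a rational subrepresentation, intersect each of its spaces with the integer lattice and reduce modulo $\ell$. The result is a subrepresentation with the same dimensions, so $c(\Q)\le c(\F_\ell)$.

For the converse, Lemma~\ref{lem:small} shows that there is an admissible map $\phi$ over $\Q$, of size at most $2^{\poly(L)}$, with $\dim\ker\phi=h\,c(\Q)$. We use only its existence. Let $r$ be its rank.

If $n$ is the total dimension, the algebra $\cA$ is spanned by products of at most $n^2$ generators. So each space $e_l\cA e_j$ has a basis of products of generators, which are integer matrices with entries of length $\poly(L)$. A nonzero $r\times r$ minor of $\phi$ is a polynomial of degree $r$ in the coefficients of the entries of $\phi$ with respect to these bases. We can replace the coefficients by integers in $\{0,\dots,r\}$ so that this minor remains a nonzero integer $\Delta$. Hadamard's inequality gives $\log|\Delta|\le2^{\poly(L)}$.

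Over $\R$, and over $\F_\ell$ when $\ell\nmid\Delta$, the new map is admissible and has rank at least $r$. By \eqref{eq:weak}, the optimal value over these fields is at most $c(\Q)$. Finally, $\Delta$ has at most $\log_2|\Delta|$ prime divisors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bl}(1)]
First check the equation in \eqref{eq:bcct}. Then choose a random prime $\ell$ with a sufficiently large polynomial number of digits, and compute $c(\F_\ell)$ by Theorem~\ref{thm:quiver}. Accept if it is zero. By Lemma~\ref{lem:modp}, we never accept when the constant is infinite, and we accept with high probability when it is finite.

For separation, suppose that the representation has $m$ spaces, total dimension $n'$, and integer weights $\sigma_j$. Use the weights
\[
 \sigma'_j:=(n'+1)^m\sigma_j+(n'+1)^{j-1},\qquad j=1,\dots,m.
\]
A $\sigma'$-optimal subrepresentation is $\sigma$-optimal, and its $\sigma'$-weight determines the dimensions of its spaces. So with high probability the computation modulo $\ell$ gives the dimension vector of an optimal subrepresentation over $\Q$. This vector defines a linear inequality valid on the Brascamp--Lieb polytope. It is violated by the exponents whenever one of the inequalities in \eqref{eq:bcct} is. The polytope is defined by inequalities with integer coefficients of absolute value at most $n$. Linear optimization therefore follows from the equivalence of separation and optimization \cite{gls}.
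\end{proof}

\subsection*{Identity testing}
A \emph{straight-line program} computes an integer from the constant $1$ by additions, subtractions and multiplications. The problem $\mathrm{EquSLP}$ asks whether this integer is zero. It is polynomial-time equivalent to identity testing for arithmetic circuits over $\Z$; see \cite{abkm}.

\begin{proof}[Proof of Theorem~\ref{thm:bl}(2)]
Given an oracle for $\mathrm{EquSLP}$, run the algorithm of Theorem~\ref{thm:quiver} over $\Q$. Store each field element as a pair of straight-line programs for a numerator and a denominator, and use the oracle for zero tests. This computes $c(\Q)=c(\R)$ in deterministic polynomial time.

Conversely, let a straight-line program compute the integer $X$. We construct a Brascamp--Lieb datum whose constant is finite if and only if $X\ne0$.

\emph{Step 1: simulating the program.} We use a version of the classical von Staudt construction. We build a sequence of real spaces $V_1,\dots,V_m$ of dimension at most three, together with subspaces $U_j\subset V_j$. Each space is of one of two types.
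\begin{itemize}
 \item A \emph{meet} space has maps to earlier spaces, and $U_j$ is the intersection of the preimages of their subspaces.
 \item A \emph{join} space has maps from earlier spaces, and $U_j$ is the sum of the images of their subspaces.
\end{itemize}

A number $y$ is represented by the line $G_y:=\{(u,yu):u\in\R\}$. Start with a meet space $V_1=\R$ having no maps to earlier spaces, so that $U_1=\R$. The map $u\mapsto(u,u)$ to a join space gives $G_1$. From $G_y$ and $G_z$, a meet space $\R^3$ gives either of the lines
\[
 \{(u,u',u''):(u,u')\in G_y,\ (u',u'')\in G_z\},\qquad \{(u,u',u''):(u,u')\in G_y,\ (u,u'')\in G_z\}.
\]
Their images under $(u,u',u'')\mapsto(u,u'')$ and $(u,u',u'')\mapsto(u,u'\pm u'')$, respectively, are $G_{yz}$ and $G_{y\pm z}$. Proceed until $G_X$ is obtained, and map it to a final join space $V_m=\R$ by the second coordinate. All the $U_j$ are lines, except that $U_m=0$ when $X=0$.

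Give $V_j$ the weight $\theta_j=4^{m-j}$ if it is a meet space, and $\theta_j=-4^{m-j}$ if it is a join space. The tuple $U$ is a subrepresentation, and we claim that it is optimal. Let $W\neq U$ be another one, and let $j$ be the first index where they differ. Then $W_j\subsetneq U_j$ for a meet space, and $W_j\supsetneq U_j$ for a join space. So $W$ loses at least $4^{m-j}$ there. It gains at most $3\sum_{l>j}4^{m-l}<4^{m-j}$ on later spaces, which proves the claim. With $c_0:=\sum_j\theta_j>0$, the optimal value is thus $c_0$ if $X\ne0$, and $c_0+1$ if $X=0$.

\emph{Step 2: moving the threshold to zero.} Add a one-dimensional space of weight $-c_0$, which receives all coordinate functionals from all the $V_j$. Add a second one-dimensional space, with maps sending its generator to each standard basis vector of each $V_j$. Choose its weight so that the whole representation has weight zero.

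A subrepresentation containing the second new space is the whole representation. One which is nonzero on some $V_j$ contains the first new space. Hence the optimal value is now $0$ if $X\ne0$, and $1$ if $X=0$.

\emph{Step 3: passing to a Brascamp--Lieb datum.} Let $E$ be the direct sum of all the spaces, $n:=\dim E$, and let $e_j$ be the projections onto the summands. For each map $a\colon V_j\to V_l$ write $l(a):=l$ and define the surjection
\[
 B_a:=e_l+ae_j\colon E\to V_l .
\]
Note that $j\ne l$ for all our maps. Let $A$ be the number of maps, and put
\[
 M:=1+n\max_j|\theta_j|,\qquad M':=(A+1)nM .
\]
For a subspace $W\subset E$ define
\[
 g(W):=M'\Bigl(\dim W-\sum_j\dim e_jW\Bigr)+\sum_j\theta_j\dim e_jW-M\sum_a\bigl(\dim B_aW-\dim e_{l(a)}W\bigr).
\]
If $W\ne\bigoplus_je_jW$, the first term is at most $-M'$ and the other two sum to less than $M+MAn\le M'$. So $g(W)<0$.

If $W=\bigoplus_je_jW$, then $B_aW=e_lW+ae_jW$. The last sum is then nonnegative, and it vanishes exactly when $W$ is a subrepresentation. So $g(W)=\theta(W)$ for subrepresentations, and $g(W)<0$ otherwise. Consequently $g(E)=0$, and $g\le0$ everywhere if and only if $X\ne0$.

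Finally, let $A_j$ be the number of maps into $V_j$. Then
\[
 \frac{g(W)}{M'}=\dim W-\sum_j\frac{M'-\theta_j-MA_j}{M'}\dim e_jW-\sum_a\frac M{M'}\dim B_aW .
\]
The displayed fractions are positive and have polynomial length. Take them as the exponents of the surjections $e_j$ and $B_a$. By \eqref{eq:bcct}, the Brascamp--Lieb constant of this datum is finite if and only if $X\ne0$.
\end{proof}

\subsection*{Final remarks}
The mean of points in a closed convex set lies in that set. So Theorem~\ref{thm:main}(1) applies equally to closed convex subsets of $\cB(K^n)$, for instance to the norms which are self-dual for a symplectic form.

Algorithm~\ref{alg:main} feeds the output of one noncommutative rank computation into another, and the degree of the resulting polynomial bound is large. We have not tried to reduce it. The argument also uses the correspondence between quivers and spaces of matrices in an essential way. It does not address moment polytopes of general group actions, such as those arising in tensor scaling.

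\end{document}
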